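\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\codim}{codim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[A Minkowski-type theorem for Kleinian packings]{A Minkowski-type theorem\\ for Kleinian sphere packings}
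\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geqslant 2$ we construct a Kleinian sphere packing of $\SSS^n$ whose residual set has Hausdorff dimension at most $n-C^{-n}$, where $C$ is an absolute constant. This is optimal up to the value of $C$. As a consequence, in every dimension there is a compact hyperbolic manifold with totally geodesic boundary whose volume exceeds its boundary area by only an exponential factor. Superintegral Kleinian packings behave differently: their residual sets have codimension $O((4\pi e/n)^{n/2})$. The construction combines a random thinning of an arithmetic hyperplane arrangement with clique decompositions of graphs and subgroup separability.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sphere packings}
Let $n\geqslant2$, and regard $\SSS^n$ as the ideal boundary of the hyperbolic space $\HH^{n+1}$. The letter $C$ denotes an absolute constant, whose value may change from line to line.

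\begin{definition}
A \emph{packing} $\sP$ is an infinite family of round balls in $\SSS^n$ with disjoint interiors and dense union. Its \emph{residual set} is the complement of these interiors. If the residual set has Hausdorff dimension $\delta$, we put $\codim\sP=n-\delta$.
\end{definition}

Thus $0\leqslant\codim\sP\leqslant1$, and a larger codimension means that the balls fill the sphere more efficiently. The next two notions come from \cite{KN,KK}.

\begin{definition}
A packing is \emph{Kleinian} if its spheres accumulate exactly on the limit set of a geometrically finite group $\Gamma_S$, called a \emph{symmetry group}. The convex core $M$ of $\Gamma_S\backslash\HH^{n+1}$ then has finite volume and totally geodesic boundary. We call $M$ a \emph{core} of the packing.
\end{definition}

\begin{definition}
The \emph{superpacking} of $\sP$ is its orbit under the group generated by the inversions in its spheres. If, for some identification $\SSS^n=\R^n\cup\{\infty\}$, all spheres of $\sP$ have integer bends (inverse radii), then $\sP$ is \emph{integral}. If this holds for the superpacking, then $\sP$ is \emph{superintegral}.
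\end{definition}

\subsection{Outline and main theorems}
The Apollonian packing is both highly symmetric and efficient, with codimension $0.694\ldots$ We ask how far these two properties are compatible in high dimensions.

Reflection groups cannot answer this question. Packings whose symmetry group is generated by finitely many reflections exist only in bounded dimension \cite{KN}; see \cite{GZ,Kol} for recent bounds on the underlying Coxeter polyhedra. Bogachev, Kolpakov and Kontorovich \cite{BKK} showed that the superintegral ones stop at $n=18$. Kapovich and Kontorovich \cite{KK} used Millson's hypersurfaces \cite{Mil} to construct superintegral Kleinian packings in all dimensions, and proved that their codimension can be arbitrarily \emph{small}. Our main result goes in the opposite direction.

\begin{main}\label{thm:A}
There is an absolute constant $C$ such that, for every $n\geqslant2$, some Kleinian packing $\sP$ of $\SSS^n$ satisfies
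$$\codim\sP\geqslant C^{-n}.$$
Its balls are pairwise disjoint, and it has a torsion-free convex cocompact symmetry group contained in an arithmetic lattice.
\end{main}

Only the value of $C$ can be improved, as the following estimate shows.

\begin{proposition}\label{prop:upper}
Every Kleinian packing $\sP$ of $\SSS^n$ with core $M$ satisfies
$$\codim\sP\leqslant 6\,\frac{\area(\partial M)}{\vol(M)}\leqslant 240\cdot1.02^{-n}.$$
\end{proposition}

Both inequalities follow from standard arguments. The second is a weak form of a theorem of Miyamoto \cite{Miy}, which is the counterpart for hyperplanes of Rogers' upper bound on packing density. Theorem~\ref{thm:A} supplies the counterpart of Minkowski's lower bound.

\begin{main}\label{thm:B}
For every $n\geqslant2$ there is a compact hyperbolic $(n+1)$-manifold $M$ with non-empty totally geodesic boundary such that
$$\vol(M)\leqslant C^n\area(\partial M).$$
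\end{main}

The superintegral packings of \cite{KN,KK,BKK} are very far from this rate.

\begin{main}\label{thm:C}
For every superintegral Kleinian packing $\sP$ of $\SSS^n$ with core $M$, both $\codim\sP$ and $\area(\partial M)/\vol(M)$ are at most $C(4\pi e/n)^{n/2}$.
\end{main}

Minkowski's bound is proved by adding balls until no more fit. This method is not available for Kleinian packings, since each ball corresponds to a whole hyperplane, which must project to an embedded hypersurface of finite area. It is not hard to find an exponentially dense family of \emph{immersed} hypersurfaces in an arithmetic manifold, and separability makes each of them embedded in a finite cover. However, they still cross one another, and separability alone does not bound the proportion that must be discarded to remove the crossings.

We therefore begin by keeping a random, exponentially small proportion of the hyperplanes. Each of them still crosses infinitely many others, but we show that their intersection graph, slightly enlarged, is built from finite pieces glued along cliques. Such a graph can be coloured piece by piece with $C^n$ colours, and separability makes the colouring periodic without increasing the number of colours (Proposition~\ref{prop:colour}). One colour in each component of the graph gives the packing.

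Colouring walls in order to separate them is an idea of Agol \cite{Agol}. The multiscale argument in \S\ref{sec:chains} is in the spirit of fractal percolation \cite{CCD}. The count in Lemma~\ref{lem:base}(2) uses the polynomial method for sets with few distances \cite{DGS}, which was applied to integral lattices in \cite{RS}.

Our construction does not produce integral packings, which leaves the following open.

\begin{question}\label{q}
Can the packings in Theorem~\ref{thm:A} be chosen integral?
\end{question}

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects the tools and constructs the arithmetic arrangement. In \S\S\ref{sec:sparse}--\ref{sec:colour} we thin and colour this arrangement. The main theorems are proved in \S\S\ref{sec:A}--\ref{sec:C}, and \S\ref{sec:remark} comments on Question~\ref{q}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic space and convex sets}\label{sec:geom}
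We use the hyperboloid model, with bilinear form $(\cdot,\cdot)$, distance $d$ and closed balls $B(x,t)$. Sets of directions at a point are measured by the uniform probability measure. The following elementary facts hold with constants independent of $n$.

Let $F$ be a closed convex set, let $x\notin F$, and let $z$ be the point of $F$ nearest to $x$. Seen from $x$, every point $b\in F$ makes an angle at most $\arcsin(1/\cosh d(x,F))\leqslant\pi e^{-d(x,F)}$ with $z$. The segment $[x,b]$ passes within $1$ of $z$, and its part outside $B(x,d(x,F))$ lies within $1$ of $F$.

For every $\alpha>0$ there is $\tau_0$ with the following property. If a broken geodesic has segments of length $\tau\geqslant\tau_0$ and interior angles at least $\alpha$, then the middle thirds of its segments lie, in their natural order, within $1/10$ of the geodesic joining its ends.

\begin{lemma}\label{lem:top}
Let $F,F'$ be closed convex sets containing points $a,a'$ with $d(a,a')\leqslant t$. If $d(x,F')\leqslant d(x,F)$, then the point $z$ of $F$ nearest to $x$ satisfies $d(z,F')\leqslant2t+3$.
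\end{lemma}

\begin{proof}
The segment $[x,a]$ passes within $1$ of $z$, so some $z'\in[x,a']$ is within $t+1$ of $z$. Then $d(x,z')\geqslant d(x,F')-t-1$, and hence $d(z',F')\leqslant t+2$.
\end{proof}

\subsection{Spherical averages}
On a hyperbolic $(n+1)$-manifold, let $T_\tau$ be the operator of averaging over spheres of radius $\tau$. Let $0\leqslant c\leqslant1/2$. On the part of $L^2$ where the Laplacian is at least $c(n-c)$, the norm of $T_\tau$ is bounded by the corresponding spherical function:
\begin{equation}\label{eq:sph}
\|T_\tau\|\leqslant\mathbb E\,(\cosh\tau+\theta\sinh\tau)^{-c}\leqslant(4e^{-\tau})^c.
\end{equation}
Here $\theta$ is a coordinate of a uniform point of $\SSS^n$. The second inequality follows from Jensen's inequality and $\mathbb E\,((1+\theta)/2)^{-1/2}\leqslant2$.

\subsection{An arithmetic arrangement}
Let $\OO=\Z[\sqrt2]$, with Galois conjugation $\sigma$, and let
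$$f=-\sqrt2\,x_0^2+x_1^2+\dots+x_{n+1}^2 .$$
The group $\Gamma_0=\mathrm{SO}^+(f,\OO)$ acts cocompactly on $\HH^{n+1}$. Write $\Gamma(N)$ for its principal congruence subgroup of level $N$. By Burger and Sarnak \cite{BS}, the first non-zero eigenvalue of $\Gamma(N)\backslash\HH^{n+1}$ is at least $(2n-1)/4$. Thus \eqref{eq:sph} applies with $c=1/2$ to functions of mean zero.

Since $f^\sigma$ is positive definite,
\begin{equation}\label{eq:norm}
|f(v)|\,f(v)^\sigma\geqslant1\qquad\text{for } 0\neq v\in\OO^{n+2}.
\end{equation}
Fix a large absolute integer $A$. Let $\cH_0$ be the $\Gamma_0$-invariant family of hyperplanes $v^\perp$, where $v\in\OO^{n+2}$, $0<f(v)\leqslant An$ and $f(v)^\sigma\leqslant An$.

\begin{lemma}\label{lem:base}\
\begin{enumerate}
\item Every point is within $1/100$ of a member of $\cH_0$.
\item There is an integer $\nu\leqslant C^n$ such that every ball of radius $10$ meets at most $\nu$ members of $\cH_0$.
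\item If $N\geqslant4An$, then distinct members of $\cH_0$ in the same $\Gamma(N)$-orbit are at distance at least $\log N$.
\item The quotient $\Gamma_0\backslash\HH^{n+1}$ is covered by $\exp(n^C)$ unit balls.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\HH^{n+1}$, let $v_\perp$ be the component of $v$ orthogonal to $x$. With respect to the Euclidean norm $\|v\|_x^2=(v,x)^2+f(v_\perp)+f(v)^\sigma$, the lattice $\OO^{n+2}$ has rank $2n+4$ and covolume at most $C^n$.

(1) Put $\eta=(An)^{-1/2}/200$. If $A$ is large, Minkowski's convex body theorem gives $v\ne0$ with $|(v,x)|\leqslant\eta$, $f(v_\perp)\leqslant An$ and $f(v)^\sigma\leqslant An$. By \eqref{eq:norm}, $|f(v)|\geqslant1/(An)>\eta^2$, so $f(v)>0$. Finally, $\sinh d(x,v^\perp)=|(v,x)|/\sqrt{f(v)}\leqslant1/200$.

(2) It suffices to treat a unit ball $B(x,1)$. The relevant vectors have $|(v,x)|\leqslant2\sqrt{An}$. Divide them into $O(\sqrt n)$ classes, in each of which $(v,x)$ varies by at most $1/2$. Let $Q(u)=f(u)+f(u)^\sigma$, an integer-valued quadratic form on $\Z^{2n+4}$.

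If $u$ is the difference of two distinct vectors of one class, then $f(u)\geqslant-1/4$, so $Q(u)>0$ by \eqref{eq:norm}. Also $Q(u)\leqslant s:=24An$. For $v$ in the class, the polynomial $w\mapsto\prod_{j=1}^s(Q(w-v)-j)$ therefore vanishes at all members of the class except $v$. These polynomials are linearly independent and have degree $2s$ in $2n+4$ variables. Hence the class has at most $2^{2s+2n+4}$ members.

(3) Let $\gamma\in\Gamma(N)$ and $u=\gamma v-v\ne0$. Then $|f(u)|f(u)^\sigma\geqslant N^4$. On the other hand, $f(u)^\sigma\leqslant4An$ and $|f(u)|\leqslant4An\,e^{t}$, where $t$ is the distance between the two hyperplanes. Thus $e^t\geqslant N$.

(4) By \eqref{eq:norm}, $\|v\|_x\geqslant1$ for $v\neq0$. Minkowski's second theorem gives $n+2$ vectors of $\OO^{n+2}$, independent over $\mathbb Q(\sqrt2)$, of norm at most $\exp(n^C)$. A bound of the same form holds for the entries of their Gram matrix, the conjugates of these entries, and the index of the submodule they generate. Hence such tuples fall into at most $\exp(n^C)$ orbits of $\Gamma_0$. By Cramer's rule, each tuple confines $x$ to a ball of radius $n^C$.
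\end{proof}

\subsection{Separability}
We use the following theorem of Bergeron, Haglund and Wise \cite{BHW}, which rests on \cite{HW}.

\begin{theorem}\label{thm:BHW}
Let $\Lambda<\Gamma_0$ be quasiconvex. Then some finite-index subgroup $\Gamma''<\Gamma_0$ retracts onto $\Lambda\cap\Gamma''$, and $\Lambda$ is an intersection of finite-index subgroups of $\Gamma_0$.
\end{theorem}

\begin{lemma}\label{lem:sep}
Let $\Gamma'<\Gamma_0$ have finite index and permute a locally finite indexed family of non-empty closed quasiconvex subsets of $\HH^{n+1}$.
\begin{enumerate}
\item There are finitely many orbits, and every stabiliser is quasiconvex.
\item For $t\geqslant1$, there is a subgroup $\Gamma_t<\Gamma'$ of index $e^{O(t)}$ under which distinct members at distance at most $t$ are inequivalent. The implied constant depends on $\Gamma'$ and on the family.
\end{enumerate}
\end{lemma}

\begin{proof}
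Only finitely many members meet a compact fundamental domain. So there are finitely many orbits, and the stabiliser $\Lambda$ of a member $F$ acts cocompactly on $F$. This proves (1).

For (2) it suffices to treat the orbit of $F$. Take a retraction $\phi\colon\Gamma''\to\Lambda\cap\Gamma''$. Replacing $\Gamma''$ by $\Gamma''\cap\Gamma'$, we may assume $\Gamma''<\Gamma'$. Let $\Gamma_t$ be the normal core in $\Gamma'$ of
$$\{\gamma\in\Gamma'':\gamma\equiv\phi(\gamma)\equiv1\bmod m\}.$$
This subgroup is normal in $\Gamma''$, so its core has index $m^{O(1)}$.

Suppose that $\gamma\in\Gamma_t$ and $d(F,\gamma F)\leqslant t$. Then $\Lambda\gamma\Lambda\subset\Gamma_t\Lambda$ contains an element $g$ of word length $O(t)$. After multiplying $g$ by one of finitely many elements of $\Lambda$, we have $g\in\Gamma_t(\Lambda\cap\Gamma'')$, so $g\equiv\phi(g)\bmod m$. The entries of $g$ and $\phi(g)$, and their conjugates, have size $e^{O(t)}$. For a suitable $m=e^{O(t)}$ this forces $g=\phi(g)$, so $\gamma\in\Lambda$.
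\end{proof}

\subsection{Clique decompositions}
A \emph{clique} is a set of pairwise adjacent vertices. A connected graph is \emph{prime} if removing a clique never disconnects it. An \emph{atom} of a graph is a maximal prime induced subgraph. We need the following case of a theorem of Halin \cite{Hal}; see also \cite{Die}.

\begin{theorem}\label{thm:halin}
Let $G$ be a countable connected graph whose prime induced subgraphs have bounded finite size. Then the atoms of $G$ are the nodes of a tree in which adjacent atoms intersect in a non-empty clique, and the atoms containing any given vertex form a subtree.
\end{theorem}

\section{Proofs}

\subsection{Sparse arrangements}\label{sec:sparse}
Let $B$ be a sufficiently large absolute constant. Choose an integer $N$ such that $D=\log N$ lies in $[B^n,2B^n]$, and let $\Gamma=\Gamma(N)$. Put
$$\eps=10^{-7},\qquad K=D^{3/2},\qquad R=D^{1/4},\qquad L=D/20,\qquad r=3J+9,$$
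where $J$ is the least integer with $(3/2)^J>2K+2$. Then $K\leqslant C^n$, $r\leqslant Cn$, and
\begin{equation}\label{eq:scales}
1\ll r\ll R\ll L,\qquad \nu\ll L,\qquad n^CD\ll K\ll L^2/R .
\end{equation}
Here $\ll$ means that the ratio is smaller than any prescribed absolute constant once $B$ is large.

A \emph{network} is a connected finite union $T$ of geodesic segments, and $|T|$ is its length. A network can be traversed by a closed path of length $2|T|$.

\begin{definition}
Let $\cH\subset\cH_0$ be $\Gamma$-invariant.
\begin{enumerate}
\item The family $\cH$ is \emph{sparse} if every network $T$ of diameter at most $D/2$ meets at most $\eps|T|+K$ of its members.
\item A \emph{witness} at a point $x$ is a non-empty set $W\subset\cH$ of hyperplanes at distance greater than $1$ from $x$, all of which meet one network $T$ with $x\in T\subset B(x,r)$ and $|T|\leqslant144|W|$.
\item A point is \emph{active} if it has a witness. It is \emph{clear} if it is not active and no member of $\cH$ is within distance $1$ of it.
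\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:random}
There is $p\geqslant C^{-n}$, independent of $B$, with the following property. Form $\cH$ by keeping each $\Gamma$-orbit of $\cH_0$ independently with probability $p$. Then $\cH$ is sparse with probability at least $1-e^{-K/2}$, and any given point is clear with probability at least $1/2$.
\end{lemma}

\begin{proof}
Fix a maximal $1$-separated subset of $\HH^{n+1}$, a point $x$ and an integer $\ell\geqslant1$. Consider a network of length at most $\ell$ and diameter at most $D/2$ which meets $B(x,1)$. Traversing it, we cover it by balls of radius $2$ centred at a sequence of $2\ell+1$ points of the separated set, each within $1$ of the network, with consecutive centres at distance at most $3$.

There are at most $C^{n\ell}$ such sequences. The balls of one sequence meet at most $3\ell\nu$ members of $\cH_0$, which lie in distinct orbits by Lemma~\ref{lem:base}(3). Since $\binom{3\ell\nu}{w}\leqslant e^{3\ell}\nu^w$, the probability that some such network meets at least $w$ members of $\cH$ is at most
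\begin{equation}\label{eq:tail}
C_1^{n\ell}(\nu p)^w,
\end{equation}
with $C_1\geqslant1$ absolute. Define $p$ by $\nu p=(4C_1^n)^{-2/\eps}$.

For $w\geqslant\eps(\ell-1)+K$, the bound \eqref{eq:tail} is at most $4^{-\ell}e^{-K}$. By Lemma~\ref{lem:base}(4), the manifold $\Gamma\backslash\HH^{n+1}$ is covered by $\exp(n^CD)$ unit balls. Summing over these balls and over $\ell$ gives the first claim.

If $x$ is not clear, then for some $w\geqslant1$ a network through $x$ inside $B(x,r)$, of length at most $144w$, meets $w$ members. The sum of \eqref{eq:tail} over $w\geqslant1$, with $\ell=144w$, is less than $1/2$.
\end{proof}

Until the end of \S\ref{sec:colour}, the family $\cH$ is sparse. For a point $x$, choose a maximal collection of disjoint witnesses at $x$. Let $S(x)$ consist of their members, together with all members of $\cH$ within distance $1$ of $x$. If the chosen witnesses have $w$ members in total, then sparsity applied to the union of their networks gives $w\leqslant144\eps w+K$. Therefore
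\begin{equation}\label{eq:S}
|S(x)|\leqslant\nu+2K .
\end{equation}
Every member of $S(x)$ meets $B(x,r)$, and $S(x)$ intersects every witness at $x$.

\subsection{Chains of hyperplanes}\label{sec:chains}
The next lemma shows that a chain of hyperplanes which looks large from $x$ must use a member of $S(x)$. The balls in its statement will account for extra edges in \S\ref{sec:cliques}.

\begin{lemma}\label{lem:chain}
Let $Y\subset\HH^{n+1}$ be $R$-separated, possibly empty, and let $d(x,Y)\geqslant R/20$. Let each of $F_1,\dots,F_m$ be either a member of $\cH$ at distance greater than $1$ from $x$, or a ball $B(y,r)$ with $y\in Y$. Suppose that $d(F_i,F_{i+1})\leqslant2$ for all $i$, and that a point of $F_1$ and a point of $F_m$ make an angle at least $1$ at $x$. Then the hyperplanes among the $F_i$ contain a witness at $x$.
\end{lemma}

\begin{proof}
Let $u_i$ be the direction from $x$ to the nearest point of $F_i$, and let $\rho_i=24e^{-d(x,F_i)}$. By \S\ref{sec:geom}, the $2$-neighbourhood of $F_i$ is seen within angle $\rho_i$ of $u_i$. Hence $\angle(u_i,u_{i+1})\leqslant\rho_i+\rho_{i+1}$.

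\emph{Step 1: a binary tree.} Put $\theta_j=10^{-j}/2$. We build a finite binary tree whose nodes are intervals of indices, with root $[1,m]$ at depth $0$. A node of depth $j$ is a leaf if it contains an index with $\rho_i\geqslant\theta_j/100$. In that case we \emph{mark} one such $F_i$.

If a node of depth $j$ is not a leaf, then its consecutive directions differ by less than $\theta_j/50$, while its first and last directions differ by at least $\theta_j$. The latter holds at the root by hypothesis, and elsewhere by the following construction. The first child begins at the first index of the node. The second child begins at the first index whose direction is at least $\theta_j/2$ from the initial one. Each child ends as soon as the direction is at least $\theta_{j+1}$ from its own initial direction.

Both children exist, and each stays within $1.2\,\theta_{j+1}$ of its initial direction. Their sets of directions are therefore disjoint, so distinct leaves mark distinct sets.

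Place a node of depth $j$ at distance $j\log10$ from $x$, in its initial direction. Each node is then within $3$ of its parent. The set marked by a leaf of depth $j\geqslant1$ has $\theta_j/100\leqslant\rho_i<\theta_j/10$, so it lies within $9$ of that leaf. The same bound holds if the root is a leaf. Thus a subtree with $t$ nodes gives a network of length at most $12t$ which meets the sets marked by all leaves it contains.

\emph{Step 2: truncation.} Call a node \emph{good} if, for some $j<J$, at least one twelfth of its descendants at relative depths $0,\dots,j$ are leaves. Let $n_j$ be the number of its descendants at relative depth $j$.

As long as fewer than a quarter of them are leaves, we have $n_{j+1}\geqslant3n_j/2$. At the first depth $j$ where at least a quarter are leaves, we thus have $n_0+\dots+n_j\leqslant3n_j$. So a node which is not good has $n_J\geqslant(3/2)^J>2K+2$.

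Suppose there is such a node, and take a deepest one. Consider its descendants down to relative depth $J$, and attach to each descendant at depth $J$ the subtree which shows that it is good. The result contains $w\geqslant n_J$ leaves and has at most $2w+12w$ nodes. Its network $T$ has length at most $168w$ and diameter at most $4r$.

The balls $B(y,r)$ are at mutual distance at least $R/2$, so $T$ meets at most $1+\eps|T|$ of them. By sparsity, $w\leqslant336\eps w+K+1$. This contradicts $w>2K+2$.

Hence the root is good. This gives $w\geqslant1$ marked sets, all met by a network of length at most $144w$ which contains $x$ and lies in $B(x,r)$. None of them is a ball, since $2r<R/20$. They form a witness.
\end{proof}

\subsection{Separating cliques}\label{sec:cliques}
If $x$ is not active, the members of $S(x)$ are at mutual distance at most $2$. We now deal with geodesics on which most points are active.

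\begin{definition}
A geodesic segment of length at least $R$ is \emph{heavy} if, in each of its subsegments of length $R$, the active points have outer measure at least $R/2$.
\end{definition}

\begin{lemma}\label{lem:heavy}
Every heavy segment $I$ lies in a network $T$, contained in the $r$-neighbourhood of $I$, which meets at least $|T|/25000$ members of $\cH$.
\end{lemma}

\begin{proof}
For each active $x\in I$ choose a witness $W_x$ and put $r_x=\min(144|W_x|,r)$. Every $H\in W_x$ has $1<d(x,H)\leqslant r_x$. The active points of $I$ have outer measure at least $|I|/4$. By Vitali's lemma, there is a finite set $X$ of them such that the intervals of radius $2r_x$ about the points $x\in X$ are disjoint and $\sum_Xr_x\geqslant|I|/80$.

A hyperplane $H$ belongs to at most two of the sets $W_x$, $x\in X$. Indeed, suppose it belongs to three, and let $x$ be the middle one of the three points. Away from $H$, the function $h=\sinh d(\cdot,H)$ satisfies $h''=h$ along $I$, and $h(x)>1$. So on one side of $x$ we have $d(x',H)\geqslant d(x',x)$ for all $x'$. For the point $x'\in X$ of our triple on that side, this gives $d(x',H)>2r_{x'}$, a contradiction.

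Let $T$ be the union of $I$ and the networks of the $W_x$, $x\in X$. Then $|T|\leqslant81\cdot144\sum|W_x|$, and $T$ meets at least $\frac12\sum|W_x|$ members.
\end{proof}

By residual finiteness, $\Gamma$ has a finite-index subgroup $\Gamma'$ whose non-trivial elements move every point by at least $R$. Let $Z$ be the set of midpoints of heavy segments of length $2L$. Let $Y$ be a maximal $\Gamma'$-invariant $R$-separated subset of $Z$. Then every point of $Z$ is within $R$ of $Y$.

\begin{lemma}\label{lem:net}
Every heavy segment $I$ of length $4L$ passes within distance $1$ of $Y$.
\end{lemma}

\begin{proof}
Suppose not. In the central half of $I$ take points $x_1,\dots,x_m$ at spacing $10R$, with $m\geqslant L/(5R)$. They lie in $Z$, so there are $y_i\in Y$ with $d(x_i,y_i)\leqslant R$. Each $y_i$ is at distance greater than $1$ from the line through $I$.

The point $y_i$ is the midpoint of a heavy segment. By convexity, the distance to the line is non-decreasing along one half $I_i$ of this segment. So $I_i$ lies in a half-space at distance greater than $1$ from the line, and it projects to within $1$ of the projection of $y_i$. Let $T_i\supset I_i$ be given by Lemma~\ref{lem:heavy}. Then $|T_i|\geqslant L$, and $T_i$ projects to within $2R$ of $x_i$.

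A hyperplane meeting $T_i$ and another $T_j$ contains a segment which passes within $1$ of one of the two points of the line at distance $5R$ from $x_i$. For each $i$ there are at most $2\nu\ll L$ such hyperplanes.

Put $\Sigma=\sum|T_i|$, and let $T$ be the union of $I$, the segments $[x_i,y_i]$ and the $T_i$. It has diameter at most $7L<D/2$ and length at most $6\Sigma$, and it meets at least $\Sigma/50000$ members of $\cH$. Sparsity gives $\Sigma\leqslant10^5K$. But $\Sigma\geqslant L^2/(5R)$, contrary to \eqref{eq:scales}.
\end{proof}

Choose the sets $S(y)$, $y\in Y$, equivariantly under $\Gamma'$. Define a graph $G$ on the vertex set $\cH$ by joining two hyperplanes if they are at distance at most $2$, or if both belong to $S(y)$ for some $y\in Y$.

For a segment $I$, let $P^\pm(I)$ be the two disjoint half-spaces bounded by the hyperplanes orthogonal to $I$ at its endpoints.

\begin{lemma}\label{lem:clique}
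Let $I$ be any segment of length $6L$. There is a point $x$ within $1$ of $I$ such that $S(x)$ is a clique of $G$ and intersects every path in $G$ from a hyperplane meeting $P^-(I)$ to a hyperplane meeting $P^+(I)$.
\end{lemma}

\begin{proof}
Let $I'$ be the central subsegment of length $4L$. If $I'$ is heavy, take $x\in Y$ from Lemma~\ref{lem:net}. Otherwise, in some subsegment of length $R$ the active points have outer measure less than $R/2$, while the points within $R/20$ of $Y$ have measure at most $R/5$. In this case take $x\in I'$ of neither kind. In both cases $S(x)$ is a clique.

Seen from $x$, the ideal endpoints of the line through $I$ make an angle at least $2\arcsin(1/\cosh1)>1.4$. Since $L$ is large, any point of $P^-(I)$ and any point of $P^+(I)$ make an angle at least $1$.

Suppose that a path as in the statement avoids $S(x)$. For each of its edges which comes from a set $S(y)$, insert the ball $B(y,r)$ between the two hyperplanes; here $y\neq x$. Lemma~\ref{lem:chain}, applied with $Y\setminus\{x\}$, gives a witness at $x$ disjoint from $S(x)$. This is impossible.
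\end{proof}

Put $q=\lceil2\nu+2K\rceil+1\leqslant C^n$. A \emph{colouring} will always be a map to $\{1,\dots,q\}$ which takes different values at vertices adjacent in $G$.

\begin{lemma}\label{lem:atoms}\
\begin{enumerate}
\item Every finite subgraph of $G$ has a colouring.
\item The members of a prime induced subgraph of $G$ are at mutual distance at most $8L$, and they all meet one ball of radius $16L+3$. In particular, such subgraphs have bounded size.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to find a vertex of degree less than $q$ in every finite subgraph. Let $H$ be a vertex farthest from a base point, and let $z\in H$ be nearest to that point. By Lemma~\ref{lem:top}, the vertices at distance at most $2$ from $H$ meet $B(z,7)$. There are at most $\nu$ of them.

Any other neighbour $H'$ lies with $H$ in some $S(y)$. Both hyperplanes meet $B(y,r)$, and by Lemma~\ref{lem:top} both meet $B(z,4r+3)$. If $d(z,y)\geqslant R/2$, then two segments joining these balls come within distance $2$ of each other, since $r\ll R$. This was excluded. So $d(z,y)<R/2$, which determines $y$. Now apply \eqref{eq:S}.

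(2) Suppose two members are at distance greater than $8L$. Apply Lemma~\ref{lem:clique} to the central part of their common perpendicular. The resulting clique contains neither member and separates them, which contradicts primality. By Lemma~\ref{lem:top}, any finitely many members meet one ball of radius $16L+3$. Their number is therefore bounded.
\end{proof}

\subsection{Periodic colourings}\label{sec:colour}

\begin{proposition}\label{prop:colour}
If $\cH$ is sparse, then $G$ has a colouring which is invariant under a finite-index subgroup of $\Gamma$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:halin} to each component of $G$. The resulting trees of atoms need not be invariant, so we work with the following canonical objects.

For $k\geqslant1$, a \emph{$k$-cluster} is a class of atoms under the equivalence relation generated by having at least $k$ common vertices. The $k$-clusters are the subtrees that remain when we delete the edges joining atoms with fewer than $k$ common vertices. Write $V(\cK)$ for the union of the atoms of a cluster $\cK$. By the Helly property of subtrees, every clique in $V(\cK)$ lies in an atom of $\cK$.

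We prove the following statement by downward induction on $k$.

\smallskip
$(*_k)$ \emph{There is a finite-index subgroup $\Gamma_k<\Gamma'$ and a $\Gamma_k$-invariant choice of a colouring $c_\cK$ of $V(\cK)$ for every $k$-cluster $\cK$.}
\smallskip

The $1$-clusters correspond to the components of $G$, so $(*_1)$ is the proposition.

Cliques have at most $q$ vertices, so the $(q+1)$-clusters are single atoms. Since $8L<D$, Lemmas~\ref{lem:base}(3) and~\ref{lem:atoms}(2) show that an element of $\Gamma$ preserving an atom or a clique fixes each of its vertices. Colouring one atom in each orbit gives $(*_{q+1})$.

Assume $(*_{k+1})$. A $k$-cluster consisting of one atom keeps its colouring. Let $\cK$ be a $k$-cluster with at least two atoms, and let $\Lambda$ be its stabiliser in $\Gamma_{k+1}$.

\emph{Step 1: a finite-index subgroup of $\Lambda$ preserves a colouring of $V(\cK)$.} Let $\cT$ be the incidence graph between the $(k+1)$-clusters $\cK'\subset\cK$ and the $k$-element cliques $S\subset V(\cK)$, with an edge when $S\subset V(\cK')$.

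This graph is a tree. To see this, contract each $(k+1)$-cluster in the tree of atoms of $\cK$. In the contracted tree, the nodes containing a given $S$ form a subtree, and every edge belongs to exactly one of these subtrees. Replacing each of them by a star with centre $S$ gives $\cT$. This description also shows that the nodes of $\cT$ containing a given vertex of $G$ form a subtree.

Choose, invariantly under $\Gamma_{k+1}$ and for all $k$-clusters at once, a colouring $c_S$ of each $k$-element clique. Choose likewise, for each edge $(\cK',S)$, a permutation $\pi_{\cK',S}$ of the colours such that $\pi_{\cK',S}\circ c_{\cK'}=c_S$ on $S$. This is possible because both colourings are injective on $S$.

Consider the assignments of permutations $g_v$ to the nodes of $\cT$ which satisfy $g_{\cK'}=g_S\,\pi_{\cK',S}$ on every edge. Since $\cT$ is a tree, there are exactly $q!$ of them. For each assignment, the maps $g_{\cK'}\circ c_{\cK'}$ agree on overlaps and define a colouring of $V(\cK)$. The group $\Lambda$ permutes the assignments, and the kernel $\Lambda'$ of this action preserves these colourings.

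\emph{Step 2: $\Lambda$ is quasiconvex.} Let $N_\cK$ be the set of points which lie within $16L+3$ of all members of some $k$-element clique in $V(\cK)$. It is closed, and it is non-empty by Lemma~\ref{lem:atoms}(2). A $k$-element clique belongs to only one $k$-cluster, so the family of all $N_\cK$ is locally finite.

Let $x_1,x_2\in N_\cK$, with cliques $S_1,S_2$. Let $I\subset[x_1,x_2]$ be a segment of length $6L$ at distance greater than $16L+3$ from both ends. The members of $S_1$ meet one of the half-spaces $P^\pm(I)$, and those of $S_2$ meet the other. Take $x$ from Lemma~\ref{lem:clique}.

Suppose that $|S(x)\cap V(\cK)|<k$. Atoms are prime, and adjacent atoms of $\cK$ share at least $k$ vertices, so $V(\cK)\setminus S(x)$ is connected. It contains a member of $S_1$ and a member of $S_2$, contrary to Lemma~\ref{lem:clique}.

Hence $S(x)\cap V(\cK)$ contains a $k$-element clique, and $x\in N_\cK$. This shows that $N_\cK$ is quasiconvex. By Lemma~\ref{lem:sep}(1), $\Lambda$ is quasiconvex and the clusters under consideration form finitely many orbits.

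\emph{Step 3: passing to a cover.} By Theorem~\ref{thm:BHW} applied to $\Lambda'$, some finite-index subgroup of $\Gamma_{k+1}$ intersects $\Lambda$ inside $\Lambda'$. Intersect these subgroups over orbit representatives, and let $\Gamma_k$ be the normal core of the result in $\Gamma_{k+1}$. The stabiliser in $\Gamma_k$ of every $k$-cluster now preserves a colouring of it. Choosing one for each $\Gamma_k$-orbit gives $(*_k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{sec:A}
Each colour class consists of disjoint hyperplanes. A single class might, however, avoid a large part of the finite cover, and the dimension of the residual set would then be too large. We prevent this by choosing colours independently in different components.

In this subsection, a \emph{component} is the union of a class of $\cH$ under the equivalence relation generated by being at distance at most $2$. When $\cH$ is sparse, Lemma~\ref{lem:chain} with $Y=\varnothing$ has two consequences:
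\begin{enumerate}
\item[(a)] a segment with both ends in a component lies within $r$ of that component;
\item[(b)] any two points of a component make an angle less than $1$ at a clear point.
\end{enumerate}

\emph{Step 1: the choice of $\cH$.} Put $\tau=12r$. Call an oriented segment of length $\tau$, with middle third $[x',y']$, \emph{useful} if $x'$ is clear and some member of $\cH$ separates $x'$ from $y'$ and is at distance greater than $r$ from both.

By Lemma~\ref{lem:base}(1), some $H\in\cH_0$ is within $1/100$ of the midpoint of the segment. A proportion at least $C^{-n}$ of the directions at the midpoint are within $\pi/3$ of the normal to $H$. For these directions, $H$ separates $x'$ from $y'$ at distance greater than $r$ from both.

Now choose $\cH$ as in Lemma~\ref{lem:random}. By Lemma~\ref{lem:base}(3), the events that $H\in\cH$ and that $x'$ is clear are independent. So the expected proportion of useful segments in $\Gamma\backslash\HH^{n+1}$ is at least $2p_1$, where $p_1\geqslant C^{-n}$ does not depend on $B$. The proportion is therefore at least $p_1$ with probability at least $p_1>e^{-K/2}$. Fix a sparse $\cH$ for which this holds, and put $\kappa=p_1/512$.

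\emph{Step 2: a random walk.} Normalise the volume of $\Gamma\backslash\HH^{n+1}$ to be $1$. Let $T'$ be the operator obtained from $T_\tau$ by giving useful segments the weight $1/e$. We claim that
\begin{equation}\label{eq:killed}
\|T'\|\leqslant1-p_1/64=1-8\kappa .
\end{equation}
Let $g,h\geqslant0$ be unit vectors in $L^2$, and put $\eta=1-\langle T_\tau g,h\rangle$. By \eqref{eq:sph}, the operator $T_\tau$ has norm at most $1/2$ on functions of mean zero. This gives $\|g-1\|^2+\|h-1\|^2\leqslant8\eta$. So the values of $g$ and $h$ at the respective ends of a segment are at least $1/2$, outside a set of segments of measure at most $32\eta$. It follows that
$$\langle T'g,h\rangle\leqslant1-\eta-\tfrac18\max(p_1-32\eta,0)\leqslant1-p_1/64,$$
which proves \eqref{eq:killed}.

Let $t$ be a large even integer. Consider a walk $x_0,\dots,x_t$ with steps of length $\tau$ in independent uniform directions, where $x_0$ is uniform modulo $\Gamma$. Let $X$ count the useful steps in its second half. By \eqref{eq:killed}, $\mathbb E\,e^{-X}\leqslant e^{-4\kappa t}$.

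Choose an absolute constant $\alpha>0$, independent of $B$, with $\alpha^n\leqslant\kappa/2$. Condition the walk on having all interior angles at least $\alpha$. This event has probability at least $(1-\alpha^n)^t\geqslant e^{-\kappa t}$. So the conditional probability that $X\leqslant\kappa t$ is at most $e^{-2\kappa t}$. By symmetry, $x_0$ and the direction from $x_0$ to $x_t$ remain uniform.

For the conditioned walk, the middle thirds of the steps follow $[x_0,x_t]$ to within $1/10$, by \S\ref{sec:geom}. Each useful step thus gives a member of $\cH$ which crosses $[x_0,x_t]$ well beyond the clear point $x'$ of that step. By (b), the component of this member contains no crossing point given by an earlier step. If the step is in the second half, this component is also disjoint from $B(x_0,t)$, again by (b).

Call a direction at $x$ \emph{rich} if the ray of length $\tau t$ in that direction crosses at least $\kappa t$ members of $\cH$ lying in distinct components, all disjoint from $B(x,t)$. We have shown that the directions which are not rich have measure at most $e^{-2\kappa t}$ on average over $x$.

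From now on, implied constants may depend on everything except $t$. By Markov's inequality, there is a $\Gamma$-invariant $1$-dense set $X_t\subset\HH^{n+1}$ with $O(1)$ orbits, at each point of which the directions that are not rich have measure $O(e^{-2\kappa t})$.

\emph{Step 3: the choice of colours.} Fix a colouring from Proposition~\ref{prop:colour}. By (a) and Lemma~\ref{lem:sep}(2), it is preserved by a subgroup $\Delta<\Gamma$ of index $e^{O(t)}$ under which distinct components at distance at most $2\tau t$ are inequivalent.

For each $\Delta$-orbit of components choose a colour, independently and uniformly. Let $\cH'$ consist of the hyperplanes which have the colour chosen for their component. This family is $\Delta$-invariant, and its members are at mutual distance greater than $2$.

For $x\in X_t$, let $U_x$ be the set of rich directions whose ray of length $\tau t$ crosses no member of $\cH'$ disjoint from $B(x,t)$. We bound the moment of order $s=t^2$ of its measure $|U_x|$.

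Take $s$ independent uniform directions at $x$. Given the earlier ones, each is within angle $e^{-t/2}$ of one of them with probability at most $se^{-t}$. So, outside an event of probability at most $2^s(se^{-t})^{s/2}\leqslant e^{-st/4}$, at least $s/2$ of the directions make mutual angles at least $e^{-t/2}$.

By (a), a component disjoint from $B(x,t)$ subtends an angle $O(e^{-t})$ at $x$. If these $s/2$ directions are rich, their rays therefore cross hyperplanes from at least $s\kappa t/2$ distinct such components. These components are inequivalent under $\Delta$, so the hyperplanes belong to $\cH'$ independently, each with probability $1/q$. Hence
$$\mathbb E\,|U_x|^s\leqslant e^{-st/4}+e^{-s\kappa t/(2q)},
\qquad
\mathbb P\bigl(|U_x|\geqslant e^{-\kappa t/(4q)}\bigr)\leqslant2e^{-\kappa t^3/(4q)}.$$
The set $X_t$ has only $e^{O(t)}$ orbits under $\Delta$. For large $t$ we can thus choose the colours so that $|U_x|<e^{-\kappa t/(4q)}$ for all $x\in X_t$.

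\emph{Step 4: the packing.} Let $\cC$ be the closure of a connected component of the complement of $\bigcup\cH'$. Let $y\in\cC$, and take $x\in X_t$ within $1$ of $y$. If $z\in\cC$, then any member of $\cH'$ separating $x$ from $z$ meets $[x,y]$. So if $d(x,z)>\tau t$, the direction from $x$ to $z$ either is not rich or lies in $U_x$. Therefore
$$\vol\bigl(\cC\cap B(y,2\tau t)\bigr)=O\bigl(e^{2n\tau t-\kappa t/(4q)}\bigr).$$

A ball of radius $1/2$ centred in $\cC$ has at least half of its volume in $\cC$. So $\cC\cap B(y,2\tau t-1)$ is covered by $m=O(e^{2n\tau t-\kappa t/(4q)})$ unit balls centred in $\cC$, for every $y\in\cC$. By convexity and induction, $\cC\cap B(y,j(2\tau t-2))$ is covered by $m^j$ unit balls.

The stabiliser $\Gamma_S$ of $\cC$ in $\Delta$ is torsion-free and acts cocompactly on $\cC$. For large $t$, its critical exponent satisfies
$$\delta\leqslant\frac{\log m}{2\tau t-2}\leqslant n-\frac{\kappa}{16q\tau}\leqslant n-C^{-n}.$$
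By Sullivan \cite{Sul1}, $\delta$ is the Hausdorff dimension of the limit set $\partial_\infty\cC$. The complement of this set is the union of the open balls cut off by the walls of $\cC$. These balls have disjoint closures, and their union is dense because $\delta<n$. In particular there are infinitely many of them. They form the required Kleinian packing. \qed

\subsection{Proof of Proposition~\ref{prop:upper} and Theorem~\ref{thm:B}}
We may assume that $\Gamma_S$ is torsion-free. Put $a=\area(\partial M)/\vol(M)$ and $c=\frac12\codim\sP\leqslant\frac12$. Since $\delta\geqslant n-1\geqslant n/2$, the bottom of the spectrum of $\Gamma_S\backslash\HH^{n+1}$ is $\delta(n-\delta)\geqslant c(n-c)$ \cite{Sul1,Sul2}.

A random geodesic starting in $M$ leaves $M$ within time $3$ with probability at most $3a$. Applying \eqref{eq:sph} to the indicator function of $M$, we obtain
$$1-3a\leqslant(4e^{-3})^c\leqslant1-c .$$
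This is the first inequality of the proposition.

For the second, we use Basmajian's shadows \cite{Bas}. Let $H$ and $H'$ be walls of the universal cover of $M$ at distance $\ell\geqslant0$, and put $g(z)=\sinh d(z,H')$ for $z\in H$. At height $h$ above $z$, the hyperbolic sine of the signed distance to $H'$ is $g(z)\cosh h-\cosh\ell\sinh h$.

The normal at $z$ thus meets $H'$ exactly when $g(z)<\cosh\ell$. This condition defines a ball or a horoball in $H$, and these sets are disjoint as $H'$ varies. If some point of the normal at height at most $1/4$ is as close to $H'$ as to $H$, then $g(z)\leqslant\frac12\cosh\ell$. This defines a concentric ball or horoball, smaller in radius by at least $\log2$, which has at most half the area modulo the stabiliser.

So over at least half of $\partial M$ the normal segments of length $1/4$ are disjoint and embedded. Hence
$$\frac1a\geqslant\frac12\int_0^{1/4}\cosh^nh\,dh\geqslant\frac{\cosh^n(1/5)}{40}\geqslant\frac{1.02^n}{40}.$$

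Theorem~\ref{thm:B} follows by applying the first inequality to the compact core $\Gamma_S\backslash\cC$ of the packing in Theorem~\ref{thm:A}. \qed

\subsection{Proof of Theorem~\ref{thm:C}}\label{sec:C}
By Proposition~\ref{prop:upper}, we may assume $n\geqslant3$, and it suffices to bound $a=\area(\partial M)/\vol(M)$.

The group $\widetilde\Gamma$ generated by $\Gamma_S$ and the inversions in the spheres of $\sP$ is a lattice \cite{KK}. It preserves the set $\mathcal E$ of unit normals of the superpacking. The bend of $u\in\mathcal E$ is $(b,u)$ for a fixed $b\neq0$. Since $\widetilde\Gamma$ acts irreducibly, both $\widetilde\Gamma b$ and $\mathcal E$ span $\R^{n+1,1}$. They pair integrally, so $\mathcal E$ generates a discrete subgroup of full rank.

For $u,u'\in\mathcal E$, this subgroup contains $2(u,u')u$, so $(u,u')$ is rational. The trace $n-2+4(u,u')^2$ of the product of the two reflections is an integer. Hence $2(u,u')\in\Z$, and the vectors $\sqrt2\,u$ are vectors of norm $2$ which generate an even lattice $\cL$.

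Let $\mu$ be the mean number of hyperplanes $v^\perp$, with $v\in\cL$ of norm $2$, crossed by a geodesic per unit length. Siegel's mean value formula \cite{Sie,BR} expresses the mean number of such vectors in a region of the quadric as the product of the singular series $\mathfrak S$ and the singular integral. For our region it gives
$$\mu=\frac{2^{n/2}\omega_n\,\mathfrak S}{\sqrt{|\det\cL|}},\qquad
\mathfrak S=\sum_{m\geqslant1}\ \sum_{j\in(\Z/m)^\times}m^{-n-2}\sum_{v\in\cL/m\cL}e^{2\pi ij((v,v)/2-1)/m},$$
where $\omega_n$ is the volume of the unit ball of $\R^n$.

Each Gauss sum over $v$ has modulus at most $m^{(n+2)/2}\sqrt{|\det\cL|}$. Thus $\mu\leqslant\zeta(n/2)\,2^{n/2}\omega_n$. On the other hand, by Crofton's formula, the hyperplanes of the superpacking are crossed at the rate $\frac12a\,\mathbb E|\theta|\geqslant a/(C\sqrt n)$. Therefore
$$a\leqslant C\sqrt n\,2^{n/2}\omega_n\leqslant C(4\pi e/n)^{n/2},$$
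as claimed. \qed

\subsection{A remark on integrality}\label{sec:remark}
By \cite{KK}, the symmetry group of an integral Kleinian packing preserves an isotropic rational form. Our argument uses the anisotropy of $f$ through \eqref{eq:norm}. For an isotropic form, parts (2) and (3) of Lemma~\ref{lem:base} fail, because a cusp can lie on infinitely many parallel hyperplanes. An approach to Question~\ref{q} along these lines would have to treat such families separately. By Theorem~\ref{thm:C}, the resulting packings could not be superintegral for large $n$, so they would be \emph{properly integral} in the sense of \cite{BKK}.

\end{document}
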